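\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Hd}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Regularization for the $2$-Hessian operator]{Regularization and Zariski decomposition for the $2$-Hessian operator on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Demailly's regularization theorem for the complex $2$-Hessian operator on every compact hermitian manifold, and show that divisorial poles suffice. We deduce a Zariski decomposition and a Nakai-Moishezon criterion for the $2$-Hessian equation, with no closedness assumption on the data. The proof rests on two facts which hold for all $k\geq2$. The polar part of the complex Hessian of a $k$-subharmonic function is a closed positive current, and poles along sets of zero $2(n-k+1)$-dimensional measure can be smoothed out.
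\end{abstract}

\maketitle

\section*{Introduction}

Consider a compact connected hermitian manifold $(X,\omega)$ of dimension $n\geq 2$ and a smooth real $(1,1)$-form $\theta$. Neither form is assumed to be closed. Given $1\leq k\leq n$ and a smooth function $f>0$, one looks for a constant $c>0$ and a function $\f$ such that
\begin{equation}\label{eq:hess}
(\theta+dd^c\f)^k\wedge\omega^{n-k}=cf\omega^n .
\end{equation}
The form $\theta+dd^c\f$ is required to be \emph{$k$-positive}, which means that $(\theta+dd^c\f)^j\wedge\omega^{n-j}>0$ for $1\leq j\leq k$. By the theorem of Sz\'ekelyhidi \cite{Sze18} and Zhang \cite{Zha17}, a smooth solution exists if and only if $\theta+dd^cv$ is $k$-positive for some smooth $v$.

Guedj and Lu \cite{GL23} solved \eqref{eq:hess} weakly when $\theta$ is semi-positive and big. An essential ingredient is a strict subsolution with analytic singularities, which they obtain from Demailly's regularization theorem \cite{Dem92}. That theorem concerns plurisubharmonic functions, whereas the natural subsolutions of \eqref{eq:hess} form the larger class $SH_k(\theta)$ of $(\theta,k)$-subharmonic functions. When $k<n$ these may have poles of type $-|z|^{2-2n/k}$ on a dense set, and the $L^2$ methods behind the theorems of Siu and Demailly do not apply to them.

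Regularization is known when $\theta$ is itself positive \cite{LN15,KN16,GL23}; see also \cite{DiP25} for a related notion of positivity. Fu, Li, Zhang and Zhang \cite{FLZZb} recently treated potentials that are in addition quasi-plurisubharmonic, and they point out that the general problem remains open. We solve it for $k=2$.

\begin{thmA}
Let $u\in SH_2(\theta)$. There are functions $u_j$ decreasing to $u$, effective $\R$-divisors $N_j$, smooth forms $\beta_j$ and numbers $\e_j\to0$ such that
$$
\theta+dd^cu_j=\beta_j+[N_j]
\qquad\text{and}\qquad
\beta_j+\e_j\omega\ \text{ is $2$-positive}.
$$
\end{thmA}

Thus $u_j$ has logarithmic poles along $N_j$ and is smooth elsewhere, however singular $u$ may be. The $2$-Hessian operator therefore behaves in all dimensions like the Monge-Amp\`ere operator on a surface. In particular it has a Zariski decomposition with no need to blow up (Corollary \ref{cor:zar}). Since the case $k=1$ is linear and the case $k=n$ is Demailly's theorem, the regularization problem is now settled for all Hessian operators on hermitian threefolds.

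\smallskip

Theorem A lets us decide when \eqref{eq:hess} can be solved. A \emph{Gauduchon weight} of a prime divisor $D$ is a smooth integrable function $g\geq0$ on $D_{\rm reg}$, not identically zero, such that $\int_Dg\,dd^cv\wedge\omega^{n-2}=0$ for all $v\in\mathcal C^\infty(X)$. If $D$ is smooth, it is unique up to a constant factor \cite{Gau77}.

\begin{thmB}
For $k=2$, equation \eqref{eq:hess} has a smooth solution if and only if the following two conditions hold.
\begin{enumerate}
\item[(i)] There is $\delta>0$ such that $\int_X(\theta-\delta\omega)\wedge\alpha\wedge\omega^{n-2}\geq0$ for every smooth $2$-positive form $\alpha$ with $dd^c(\alpha\wedge\omega^{n-2})=0$.
\item[(ii)] $\int_Dg\,\theta\wedge\omega^{n-2}>0$ for every prime divisor $D$ and every Gauduchon weight $g$ of $D$.
\end{enumerate}
\end{thmB}

For $n=2$ this is in the spirit of the criteria of Buchdahl \cite{Buc99} and Lamari \cite{Lam99}. For K\"ahler $\omega$ and closed $\theta$, numerical criteria for Hessian equations were obtained in \cite{FZZ26,CNX26,FLZZa}. They rely on the invariance of Hessian masses, which fails in our setting.

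\smallskip

Both theorems follow from a result valid for every $k$. Write $\Hd^s$ for Hausdorff measure, and set
$$
\nu(u,x):=\liminf_{r\to0}\frac{\sup_{B(x,r)}u}{\log r}\in[0,+\infty].
$$
This is the Lelong number when $u$ is quasi-plurisubharmonic.

\begin{thmC}
Let $u\in SH_k(\theta)$.
\begin{enumerate}
\item If $k\geq2$, then $\one_{\{u=-\infty\}}(\theta+dd^cu)$ is a closed positive current.
\item Let $c>0$ and assume that $\Hd^{2(n-k+1)}(\{\nu(u,\cdot)\geq c\})=0$. Then $u$ is the decreasing limit of smooth functions $u_j$ such that $\theta+C_0c\,\omega+dd^cu_j$ is $k$-positive. The constant $C_0$ depends only on $(X,\omega)$.
\end{enumerate}
\end{thmC}

For instance, \eqref{eq:hess} has a smooth solution as soon as $SH_k(\theta-\delta\omega)$ contains, for some $\delta>0$, a function whose polar set has zero $\Hd^{2(n-k+1)}$-measure. The exponent is optimal (Remark \ref{rem:sharp}).

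Part (1) makes Siu's theorem \cite{Siu74} available for $k$-subharmonic functions. It shows that, once divisors are subtracted, the set $\{\nu\geq c\}$ has zero $\Hd^{2n-2}$-measure. For $k=2$ this is exactly the hypothesis of part (2). For $3\leq k<n$ subvarieties of codimension $2,\dots,k-1$ should also intervene, and we do not prove the analogue of Theorem A in that range.

The proof of (1) adapts Sibony's proof of the Skoda-El Mir theorem \cite{Sib85}, with a pointwise inequality in place of positivity. Earlier, Chu and McCleerey \cite{CM22} had shown that poles along a given submanifold of codimension less than $k$ in a K\"ahler manifold are logarithmic, of constant strength. For (2) we use a sup-convolution with a logarithmic penalty, and an auxiliary real Monge-Amp\`ere equation where that construction fails. Sup-convolutions were applied to hermitian Hessian equations by Cheng and Xu \cite{CX25}. The idea of covering the set of large Lelong numbers by a second subsolution comes from Demailly-P\u{a}un \cite{DP04} and Chen \cite{Che21}.

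\section{Preliminaries}

We use $dd^c=\frac i\pi\partial\bar\partial$. For each prime divisor $D$ we fix a hermitian metric on $\mathcal O(D)$, with Chern form $\Theta_D$ and canonical section $s_D$, so that $dd^c\log|s_D|=[D]-\Theta_D$. We extend $D\mapsto\Theta_D$ linearly to $\R$-divisors.

\subsection{$(\theta,k)$-subharmonic functions}

\subsubsection{Definition}
Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of a real $(1,1)$-form with respect to $\omega$, and let $\sigma_j$ be their elementary symmetric functions. The $k$-positive forms at a point make up an open convex cone, which is preserved when eigenvalues are increased \cite{Gar59}. We call the forms in its closure \emph{$k$-semipositive}. If $\lambda_n\geq-C$ and $\lambda_k$ is large enough in terms of $C$, the form is $k$-positive.

Since $2\sigma_2=\sigma_1^2-|\lambda|^2$, the $2$-semipositive cone is the future cone of the Lorentzian pairing $\alpha\wedge\beta\wedge\omega^{n-2}/\omega^n$. It is therefore self-dual for this pairing, and $|\lambda|\leq\sigma_1$ on it.

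\begin{definition}
An upper semicontinuous function $u:X\to[-\infty,+\infty)$, not identically $-\infty$, belongs to $SH_k(\theta)$ if $\theta+dd^c\phi$ is $k$-semipositive at $x$ whenever a $\mathcal C^2$ function $\phi$ touches $u$ from above at $x$.
\end{definition}

We recall the distributional description of this class (see \cite{HL13} and \cite[Section 1.1]{GL23}). Call a current $T$ \emph{$k$-semipositive} if
$$
T\wedge\alpha_1\wedge\dots\wedge\alpha_{k-1}\wedge\omega^{n-k}\geq0
$$
for all locally defined smooth $k$-positive forms $\alpha_i$. If $u\in SH_k(\theta)$, then $u\in L^1$ and $\theta+dd^cu$ is $k$-semipositive. Conversely, a distribution with this property is represented by a unique element of $SH_k(\theta)$.

Assume now that $k\geq2$. Then $SH_k(\theta)\subset SH_2(\theta)$, and we have the following two facts.
\begin{itemize}
\item The coefficients of $T=\theta+dd^cu$ are measures dominated by $T\wedge\omega^{n-1}$, as one sees by testing against $(\omega\pm\e\beta)\wedge\omega^{n-2}$. The restriction of $T$ to a Borel set is again $k$-semipositive.
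\item In a small chart where $\omega$ is close to the euclidean metric, the euclidean trace of a $2$-semipositive form is comparable to its norm. Hence $u+A|z|^2$ is subharmonic in the usual sense when $A$ is large.
\end{itemize}

\subsubsection{Smooth approximation}
By \cite[Lemma 3.20]{KN16} (see also \cite[Section 1.1.2]{GL23}), for $A>0$ every function in $SH_k(A\omega)$ is a decreasing limit of smooth functions in $SH_k(A\omega)$.

We also use regularized maxima \cite[I.5.18]{Dem}. The $dd^c$ of a regularized maximum dominates a convex combination of the $dd^c$ of those entries which are close to the maximum. It therefore preserves $k$-positivity. The next lemma is a form of Richberg's theorem.

\begin{lemma}\label{lem:rich}
Let $v\in SH_k(\theta)$ be semiconvex in local coordinates, and let $\e>0$. There is a smooth function $\tilde v$ such that $|\tilde v-v|<\e$ and $\theta+\e\omega+dd^c\tilde v$ is $k$-positive.
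\end{lemma}

\begin{proof}
By Alexandrov's theorem, $\theta+dd^cv\geq\tau$ for a measurable form $\tau\geq-A\omega$ which is $k$-semipositive almost everywhere. Work in a chart, and let $y$ be close to $x$. The eigenvalues $\lambda_i'$ of $\tau(y)$ with respect to $\omega(x)$ differ from its eigenvalues $\lambda_i$ with respect to $\omega(y)$ by factors in $[1-\eta,1+\eta]$, where $\eta=O(|x-y|)$. Thus $\lambda_i'\geq(1-\eta)\lambda_i-2\eta A$, and $\tau(y)+2\eta A\omega(x)$ is $k$-semipositive with respect to $\omega(x)$.

By convexity of the cone, the convolutions of $v$ at a small enough scale belong to $SH_k(\theta+\frac\e4\omega)$ on relatively compact subsets of the chart. They converge uniformly to $v$.

Take finitely many coordinate balls $B_a'\Subset B_a$ such that the $B'_a$ cover $X$. Take smooth functions $-1\leq\tau_a\leq0$, equal to $0$ on $B_a'$ and to $-1$ near $\partial B_a$. Fix a small $\eta>0$, and let $v_a$ be a convolution on $B_a$ with $|v_a-v|<\eta/4$. A regularized maximum of the functions $v_a+\eta\tau_a$ has the required properties.
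\end{proof}

\subsection{An auxiliary Monge-Amp\`ere equation}

Near a small set one can gain an arbitrary amount of $k$-positivity with a small potential.

\begin{lemma}\label{lem:null}
Let $E\subset X$ be compact with $\Hd^{2(n-k+1)}(E)=0$. For every $\e>0$ there is $\chi\in\mathcal C^\infty(X)$ such that
$$
|\chi|\leq\e,\qquad dd^c\chi\geq-\e\omega\ \text{ on }X,\qquad \lambda_k(dd^c\chi)\geq1/\e\ \text{ on }E .
$$
In particular, $\theta+dd^c\chi$ is $k$-positive near $E$ when $\e$ is small.
\end{lemma}

\begin{proof}
Put $p=n-k+1$. Fix finitely many charts onto the unit ball, indexed by $a$. Fix cut-off functions $\eta_a\geq0$ supported in $\{|z|<1/2\}$ and equal to $1$ on compact sets $K_a$ which cover $X$. For $I\subset\{1,\dots,n\}$ with $|I|=p$, let $\pi_I:\C^n\to\C^p$ be the coordinate projection.

The compact set $F=\pi_I(E\cap K_a)$ has Lebesgue measure zero. So there is a smooth $g>0$ on the closed unit ball of $\C^p=\R^{2p}$ such that $g\geq\e^{-2p}$ on $F$ and $\int g\leq\e^{2p}$. By \cite{CNS84}, the problem $\det D^2f=g$ with zero boundary values has a smooth convex solution $f=f_{a,I}$.

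Alexandrov's estimate $\sup|f|^{2p}\leq C\int g$ gives $|f|\leq C\e$. By convexity, $|\nabla f|\leq C\e$ on the ball of radius $1/2$. The inequality of arithmetic and geometric means gives $\Delta f\geq2p/\e$ on $F$. Set
$$
\chi=\sum_{a,I}\eta_a\cdot f_{a,I}\circ\pi_I,\qquad Q_a=\sum_I dd^c(f_{a,I}\circ\pi_I)\geq0 .
$$
Then $|\chi|\leq C\e$ and $dd^c\chi\geq\sum_a\eta_aQ_a-C\e\omega$.

Let $x\in E\cap K_a$ and let $W\subset\C^n$ be a subspace of dimension $p$. By the Cauchy-Binet formula there is $I$ such that $\pi_I:W\to\C^p$ is invertible, with inverse bounded by a dimensional constant. The largest eigenvalue of $Q_a(x)|_W$ is therefore at least $1/(C\e)$. As $W$ is arbitrary, the min-max formula gives $\lambda_k(Q_a(x))\geq1/(C\e)$. The constants do not depend on $\e$, so the lemma follows after rescaling $\e$.
\end{proof}

\section{Siu decomposition}

Throughout this section $k\geq2$ and $u\in SH_k(\theta)$. We set
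$$
T=\theta+dd^cu,\qquad P=\{u=-\infty\}.
$$
We start with a chain rule. Below, $g(-\infty)$ is the constant value of $g$ near $-\infty$.

\begin{lemma}\label{lem:chain}
Let $w$ be subharmonic on a ball of $\C^n$, and assume that $dd^cw$ has measure coefficients. Let $G\in\mathcal C^\infty(\R)$ and $g=G'$, and assume that $g'$ has compact support. Then
\begin{equation}\label{eq:chain}
g(w)\,dd^cw=dd^cG(w)-g'(w)\,dw\wedge d^cw .
\end{equation}
If smooth subharmonic functions $w_i$ decrease to $w$, then $g(w_i)\,dd^cw_i\to g(w)\,dd^cw$ weakly.
\end{lemma}

\begin{proof}
Choose $L$ such that $g'=0$ on $(-\infty,-L+1]$. The last term of \eqref{eq:chain} only involves $v=\max(w,-L)$, which lies in $W^{1,2}_{\rm loc}$. The functions $v_i=\max(w_i,-L)$ converge to $v$ in $W^{1,2}_{\rm loc}$, because for any cut-off function $\eta$
$$
\int\eta^2|\nabla(v_i-v)|^2\leq2\int\eta^2(v_i-v)\,\Delta v+4\int|\nabla\eta|^2(v_i-v)^2 .
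$$
Moreover $G(w_i)\to G(w)$ in $L^1_{\rm loc}$. Since \eqref{eq:chain} holds for $w_i$, the currents $g(w_i)\,dd^cw_i$ converge to the right-hand side of \eqref{eq:chain}.

It remains to identify this limit for one approximating sequence. We take the radial mollifications $w_\e=w*\rho_\e$. For a test form $\phi$ with constant-frame coefficients,
$$
\int g(w_\e)\,dd^cw_\e\wedge\phi=\int dd^cw\wedge\big[(g(w_\e)\phi)*\rho_\e\big].
$$
The bracket is uniformly bounded, and we claim that it tends to $g(w(x))\phi(x)$ at every point $x$. If $w(x)=-\infty$, this follows from upper semicontinuity. Otherwise $w_\e\leq w(x)+o(1)$ on $B(x,\e)$, while $w_\e*\rho_\e(x)\geq w(x)$. Hence $\int|w_\e(y)-w(x)|\rho_\e(x-y)\,dy\to0$, and the claim holds because $g$ is Lipschitz. Dominated convergence finishes the proof.
\end{proof}

The next statement is Theorem C(1).

\begin{theorem}\label{thm:polar}
The current $\one_PT$ is closed and positive.
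\end{theorem}

\begin{proof}
Choose $A>0$ with $u\in SH_2(A\omega)$, and smooth $u_i\in SH_2(A\omega)$ decreasing to $u$. On a small coordinate ball, add the same function $A'|z|^2-A''$ to $u$ and to all the $u_i$. We obtain smooth subharmonic functions $w_i\leq0$ which decrease to a function $w$, and such that the closed forms $T_i=dd^cw_i$ are $2$-semipositive. The $T_i$ have locally uniformly bounded mass. Since $P$ has Lebesgue measure zero, $\one_PT=\one_P\,dd^cw$.

Fix a smooth nonincreasing function $g$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,+\infty)$. Put $g_M(t)=g(t/M)$, and let $G_M$ be the primitive of $g_M$ with $G_M(0)=0$. As $M\to+\infty$,
$$
g_M(w)\,dd^cw\to\one_P\,dd^cw\qquad\text{and}\qquad G_M(w)\to0\ \text{ in }L^1_{\rm loc}.
$$
Since $g_M'\leq0$, formula \eqref{eq:chain} shows that $\one_P\,dd^cw$ is positive.

To prove that it is closed, we first establish a pointwise inequality. Let $\lambda$ be the eigenvalues of $T_i$ at a point, and put $b_a=\sigma_1-\lambda_a\geq0$. Write $\lambda|a$ for $\lambda$ with the $a$-th entry removed. From $0\leq\sigma_2=\lambda_ab_a+\sigma_2(\lambda|a)$ we get
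$$
\sum_{l\neq a}\lambda_l^2=b_a^2-2\sigma_2(\lambda|a)\leq b_a^2+2\lambda_ab_a\leq2b_a\sigma_1 .
$$
Let $\xi_a$ be the components of $\partial w_i$ in a unitary frame which diagonalizes $T_i$. Up to dimensional factors, $|dw_i\wedge T_i|^2$ equals $\sum_a|\xi_a|^2\sum_{l\neq a}\lambda_l^2$, while
$$
q_i:=\frac{dw_i\wedge d^cw_i\wedge T_i\wedge\omega^{n-2}}{\omega^n}
$$
equals $\sum_a|\xi_a|^2b_a$. Therefore $q_i\geq0$ and
\begin{equation}\label{eq:pointwise}
|dw_i\wedge T_i|^2\leq C\,q_i\,\sigma_1(T_i).
\end{equation}

Next let $\eta\geq0$ be a cut-off function and $W_i=\{-2M\leq w_i\leq-M\}$. We use successively $T_i^2\wedge\omega^{n-2}\geq0$, $dT_i=0$ and $w_i\leq0$ to obtain
\begin{equation}\label{eq:energy}
\begin{aligned}
\frac{e^{-2}}{M^2}\int_{W_i}\eta\,q_i\,\omega^n
&\leq\int\eta\,dd^c\big(e^{w_i/M}\big)\wedge T_i\wedge\omega^{n-2}\\
&=\int e^{w_i/M}\,T_i\wedge dd^c(\eta\,\omega^{n-2})\leq C .
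\end{aligned}
\end{equation}
The constant is independent of $i$ and $M$.

Let $0\leq b\leq1$ be smooth, supported in $[-3,-1/2]$ and equal to $1$ on $[-2,-1]$. We have $d(g_M(w_i)T_i)=g_M'(w_i)\,dw_i\wedge T_i$ and $|g'_M(w_i)|\leq CM^{-1}\one_{W_i}$. Let $\phi$ be a test form supported in $\{\eta=1\}$. By \eqref{eq:pointwise}, \eqref{eq:energy} and the Cauchy-Schwarz inequality,
$$
\Big|\int g_M(w_i)\,T_i\wedge d\phi\Big|^2\leq C\|\phi\|_\infty^2\int\eta\,b(w_i/M)\,T_i\wedge\omega^{n-1}.
$$
Lemma \ref{lem:chain} allows us to let $i\to\infty$ on both sides:
$$
\Big|\int g_M(w)\,dd^cw\wedge d\phi\Big|^2\leq C\|\phi\|_\infty^2\int_{\{-3M\leq w\leq-M/2\}}\eta\,dd^cw\wedge\omega^{n-1}.
$$
The measure on the right is finite, and the indicator functions of the domains of integration tend to $0$ everywhere. Letting $M\to+\infty$ shows that $\one_P\,dd^cw$ is closed.
\end{proof}

Let $a_D(u)\geq0$ be the generic Lelong number of $\one_PT$ along a prime divisor $D$. By Siu's theorem \cite{Siu74}, the sets where the Lelong number of a closed positive current is at least $c>0$ are analytic, and $\one_PT\geq\sum_Da_D(u)[D]$. In particular only finitely many $D$ satisfy $a_D(u)\geq c$. We set
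$$
N_c=\sum_{a_D(u)\geq c}a_D(u)\,D,\qquad \psi_c=\sum_{a_D(u)\geq c}a_D(u)\log|s_D| .
$$

\begin{corollary}\label{cor:siu}
For each $c>0$ we have $u=u^c+\psi_c$, where $u^c\in SH_k(\theta-\Theta_{N_c})$ and
$$
\Hd^{2n-2}\big(\{\nu(u^c,\cdot)\geq c\}\big)=0 .
$$
\end{corollary}

\begin{proof}
The current $S=\one_PT-[N_c]$ is closed and positive, and
$$
\theta-\Theta_{N_c}+dd^c(u-\psi_c)=\one_{X\setminus P}T+S
$$
is $k$-semipositive. This defines $u^c$. The equality $u=u^c+\psi_c$ holds everywhere, since locally both sides are subharmonic up to a smooth function.

In a small chart let $w=u^c+A|z|^2$ be subharmonic, with Riesz measure $\mu=\frac1{2\pi}\Delta w$. Let $\vartheta(\mu,x,r)$ be the quotient of $\mu(B(x,r))$ by the volume of a ball of radius $r$ in $\C^{n-1}$. By Jensen's formula, this is the derivative with respect to $\log r$ of the mean of $w$ on $\partial B(x,r)$. Since the supremum dominates the mean,
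$$
\nu(u^c,x)\leq\limsup_{r\to0}\vartheta(\mu,x,r).
$$
We have $\mu\leq\mu_S+\mu'$, where $\mu_S$ is the trace measure of $S$ and $\mu'$ is a positive measure with $\mu'(P)=0$. The density theorem \cite[Theorem 6.9]{Mat95} gives $\vartheta(\mu',x,r)\to0$ for $\Hd^{2n-2}$-almost every $x\in P$. Also $\vartheta(\mu_S,x,r)$ tends to the Lelong number of $S$ at $x$. This is less than $c$ outside an analytic set of dimension at most $n-2$, by the choice of $N_c$. Finally $\nu(u^c,\cdot)=0$ outside $P$, because $u^c$ is finite there.
\end{proof}

\begin{corollary}\label{cor:mono}
If $u,v\in SH_k(\theta)$ and $v\leq u+C$, then $a_D(v)\geq a_D(u)$ for all $D$.
\end{corollary}

\begin{proof}
Suppose that $a:=a_D(u)>a_D(v)$. Apply Corollary \ref{cor:siu} with $c=a$ to $u$. As $u^a$ is bounded above, we get $v\leq a\log|s_D|+C'$. Now apply it to $v$. Near a general point of $D$ the function $v-v^a$ is smooth. So $\nu(v^a,\cdot)\geq a$ on an open subset of $D$, which is a contradiction.
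\end{proof}

\section{Proof of the main theorems}

\subsection{Smoothing}

Here $1\leq k\leq n$ is arbitrary. We prove Theorem C(2) in the following form. Applying it repeatedly, with $h$ the minimum of the previous approximant and a continuous majorant of $u$, yields a decreasing sequence.

\begin{theorem}\label{thm:smooth}
There is $C_0=C_0(X,\omega)$ with the following property. Let $u\in SH_k(\theta)$ and $c>0$ satisfy $\Hd^{2(n-k+1)}(\{\nu(u,\cdot)\geq c\})=0$. For every continuous function $h>u$ there is a smooth function $v$ such that $u<v<h$ and $\theta+C_0c\,\omega+dd^cv$ is $k$-positive.
\end{theorem}

\begin{proof}
Fix a smooth function $\delta$ on $X\times X$ which is positive off the diagonal and equal to the squared distance near it. For $r>0$ set
$$
w_r(x)=\max_{y\in X}\Big\{u(y)-\frac c2\log\big(r^2+\delta(x,y)\big)\Big\}.
$$
This function is continuous and semiconvex. As $r\searrow0$, the function $w_r+c\log r$ decreases to $u$. On the other hand $w_r$ increases to a lower semicontinuous function $w_0$ with values in $(-\infty,+\infty]$. If $w_0(x)<+\infty$, then $u\leq\frac c2\log\delta(x,\cdot)+w_0(x)$, so $\nu(u,x)\geq c$.

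\smallskip
\emph{Step 1. There are $C_1=C_1(X,\omega)$ and $m\in\R$ such that, for every $r$, the function $w_r$ is $(\theta+C_1c\,\omega,k)$-subharmonic on $\{w_r>m\}$.}

Let $\delta_0>0$ be small and put $m=\sup_Xu-\frac c2\log\delta_0$. Suppose that $w_r(x)>m$ and that $\phi$ touches $w_r$ from above at $x$. Let $y$ realize the maximum defining $w_r(x)$. Then $\delta(x,y)<\delta_0$, so $x$ and $y$ lie in a common chart of a fixed finite atlas.

Choose a complex linear map $U$ with $U^*\omega(y)=\omega(x)$ and $\|U-{\rm Id}\|\leq C|x-y|$. Set
$$
F(z)=y+U(z-x),\qquad \Delta(z)=\delta(z,F(z)).
$$
The function $\delta(z,z')$ is a quadratic form in $z'-z$ with smooth coefficients. The affine map $F(z)-z$ has value and derivative $O(|x-y|)$ at $x$. Hence $|D^2\Delta(x)|\leq C|x-y|^2\leq C'\Delta(x)$, and at the point $x$
\begin{equation}\label{eq:loss}
dd^c\log(r^2+\Delta)\leq\frac{dd^c\Delta}{r^2+\Delta}\leq C''\omega .
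\end{equation}
These constants depend only on $(X,\omega)$.

By the definition of $w_r$, we have $u\circ F\leq\phi+\frac c2\log(r^2+\Delta)$ near $x$, with equality at $x$. The map $F$ is biholomorphic and its differential at $x$ is unitary. Thus
$$
F^*\theta+dd^c\phi+\frac c2\,dd^c\log(r^2+\Delta)
$$
is $k$-semipositive at $x$. If $\delta_0$ is small enough in terms of $\theta$ and $c$, then $F^*\theta\leq\theta+c\,\omega$ at $x$. Together with \eqref{eq:loss}, this proves Step 1.

\smallskip
\emph{Step 2. Gluing.}

The set $E=\{w_0\leq m+3\}$ is compact and contained in $\{\nu(u,\cdot)\geq c\}$. Lemma \ref{lem:null} provides a smooth $\chi$ with $|\chi|\leq1$ such that $\theta+dd^c\chi$ is $k$-positive on an open set $V\supset E$. By compactness of $X\setminus V$, we have $w_r>m+3$ on $X\setminus V$ for all small $r$. For such $r$ put
$$
v_r=\max(w_r,\chi+m+2)+c\log r .
$$
Where the maximum equals $w_r$, we have $w_r\geq m+1$ and Step 1 applies. Elsewhere $w_r<m+3$, so the point lies in $V$. Hence $v_r\in SH_k(\theta+C_1c\,\omega)$.

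The functions $v_r$ are semiconvex and decrease to $u$ as $r\searrow0$. So $u\leq v_r<h$ for small $r$. We conclude by applying Lemma \ref{lem:rich} to $v_r+\eta$ with $\eta>0$ small, and take $C_0=C_1+1$.
\end{proof}

\begin{remark}\label{rem:sharp}
The exponent $2(n-k+1)$ cannot be increased when $k\geq2$. Let $Y=\mathbb P^{n-k+1}$ be the zero section in the projective completion $X$ of $\mathcal O(-1)^{\oplus(k-1)}$, and let $\zeta$ be the fibre variable. Near $Y$ we have $dd^c\log|\zeta|\geq\pi^*\omega_{FS}$. Cutting off $\log|\zeta|$, we obtain a form $\theta$ equal to $-\pi^*\omega_{FS}$ near $Y$ and a $\theta$-plurisubharmonic function with poles only along $Y$. A $k$-positive form has positive trace on every subspace of dimension $n-k+1$. Looking at a maximum of $v|_Y$, we see that $\theta+\e\omega+dd^cv$ cannot be $k$-positive when $v$ is smooth and $\e$ is small.
\end{remark}

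\begin{remark}
The proof of Theorem \ref{thm:smooth} applies to any open convex symmetric cone of eigenvalues which contains the positive orthant and the vector with $k$ entries $1$ and $n-k$ entries $0$. With $k=n-p+1$, this includes the currents satisfying $T\wedge\omega^{p-1}\geq0$ studied in \cite{DiP25}.
\end{remark}

\subsection{Proof of Theorem A}

Let $u\in SH_2(\theta)$, and let $h_j>u$ be continuous functions decreasing to $u$. We apply Corollary \ref{cor:siu} with $c=1/j$, and write the result as $u=u'_j+\psi_j$, with divisor $N_j$. For $k=2$ we have $2(n-k+1)=2n-2$. Hence Theorem \ref{thm:smooth} applies to $u_j'\in SH_2(\theta-\Theta_{N_j})$ with $c=1/j$.

We construct smooth functions $v_j>u_j'$ by induction. The functions $-\psi_j$ and $\psi_{j-1}-\psi_j$ are nonnegative combinations of the $-\log|s_D|$, so they are continuous with values in $(-\infty,+\infty]$. Therefore
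$$
h=\min\big\{\,h_j-\psi_j,\ \ v_{j-1}+(\psi_{j-1}-\psi_j),\ \ 1+\sup\nolimits_Xu'_j\,\big\}
$$
is continuous and finite; the middle term is omitted for $j=1$. We have $h>u_j'$, because $u=u_j'+\psi_j$ and $u'_{j-1}=u'_j+(\psi_j-\psi_{j-1})$.

Theorem \ref{thm:smooth} gives a smooth $v_j$ with $u'_j<v_j<h$ such that $\beta_j+C_0j^{-1}\omega$ is $2$-positive, where $\beta_j=\theta-\Theta_{N_j}+dd^cv_j$. The function $u_j=v_j+\psi_j$ satisfies
$$
u\leq u_j\leq\min(h_j,u_{j-1})\qquad\text{and}\qquad\theta+dd^cu_j=\beta_j+[N_j].
$$
This proves Theorem A. \qed

\medskip

Say that $\theta$ is \emph{$2$-big} if $SH_2(\theta-\delta\omega)\neq\emptyset$ for some $\delta>0$. Say that it is \emph{$2$-nef} if for every $\e>0$ some smooth form $\theta+\e\omega+dd^cv$ is $2$-positive. By Theorem A, a $2$-big form admits a function $\rho$ such that
\begin{equation}\label{eq:barrier}
\theta+dd^c\rho=\beta+[N_\rho],
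\end{equation}
where $\beta$ is smooth and $2$-positive, and $N_\rho$ is an effective $\R$-divisor. So a barrier with analytic singularities, of the kind used in \cite{GL23}, exists automatically. We also obtain the counterpart of the Zariski decomposition on surfaces \cite{Bou04}.

\begin{corollary}\label{cor:zar}
If $\theta$ is $2$-big, there is a smallest effective $\R$-divisor $N$ such that $\theta-\Theta_N$ is $2$-nef.
\end{corollary}

\begin{proof}
Let $V\in SH_2(\theta)$ be the upper semicontinuous envelope of the nonpositive elements of $SH_2(\theta)$, and let $N=\sum_Da_D(V)D$. By Corollary \ref{cor:mono}, $N\leq N_\rho$, so the sum is finite. Corollary \ref{cor:siu} and Theorem \ref{thm:smooth}, applied with $c\to0$, show that $\theta-\Theta_N$ is $2$-nef.

Suppose that $\theta-\Theta_{N'}$ is $2$-nef, with $N'=\sum b_DD$ effective. Fix $0<\eta<1$. If $\e$ is small and $\theta-\Theta_{N'}+\e\omega+dd^cv$ is $2$-positive, then
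$$
(1-\eta)\Big(v+\sum b_D\log|s_D|\Big)+\eta\rho\in SH_2(\theta).
$$
Corollary \ref{cor:mono} gives $(1-\eta)N'+\eta N_\rho\geq N$. Let $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem B}

By \cite{Sze18,Zha17}, we have to show that (i) and (ii) hold if and only if $\theta+dd^cv$ is $2$-positive for some smooth $v$. The conditions are unchanged when $\theta$ is replaced by $\theta+dd^cv$. They hold for a $2$-positive form, since such a form pairs positively with $2$-positive forms and has positive trace on every hyperplane. We now assume (i) and (ii).

\smallskip
\emph{Step 1. The form $\theta$ is $2$-big.}

This is Lamari's duality argument \cite{Lam99}. Let $g_0>0$ be smooth with $dd^c(g_0\omega^{n-1})=0$ \cite{Gau77}. Let $\mathcal K$ be the cone of forms $\gamma+dd^cv$, with $\gamma$ smooth and $2$-positive and $v$ smooth.

Suppose that $\theta'=\theta-\delta\omega$ is not in the closure of $\mathcal K$ in the space of currents. By the Hahn-Banach theorem, some smooth form $\alpha\wedge\omega^{n-2}$ is nonnegative on $\mathcal K$ and negative on $\theta'$. This form is $dd^c$-closed, and $\alpha$ is $2$-semipositive by self-duality. Then $\alpha+\eta g_0\omega$ violates (i) for small $\eta>0$.

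Hence $\theta'$ is the limit of a net $\gamma_i+dd^cv_i$ in $\mathcal K$, and we may assume that each $v_i$ has mean zero. Pairing with $g_0\omega^{n-1}$ bounds the masses of the $\gamma_i$. So a subnet converges to a $2$-semipositive current $T$. Along it the Laplacians of the $v_i$ converge as distributions. Applying the Green operator, $v_i$ converges to a distribution $-u$. Thus $T=\theta'+dd^cu$, and $SH_2(\theta')\neq\emptyset$.

\smallskip
\emph{Step 2. For each prime divisor $D$ there is $f\in\mathcal C^\infty(X)$ such that $\theta+dd^cf$ is $2$-positive near $D$.}

Let $\mathcal N$ be the closure of $\{(x,T_xD):x\in D_{\rm reg}\}$ in the bundle of hyperplanes of $TX$. For a $(1,1)$-form $\alpha$, let $\ell_\alpha(x,H)$ be the trace of $\alpha(x)|_H$. This is a continuous function on the compact space $\mathcal N$.

We claim that $\ell_{\theta+dd^cf}>0$ on $\mathcal N$ for some smooth $f$. Otherwise the Hahn-Banach theorem gives a probability measure $m$ on $\mathcal N$ such that
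$$
\int\ell_\theta\,dm\leq0\qquad\text{and}\qquad\int\ell_{dd^cf}\,dm=0\quad\text{for all }f\in\mathcal C^\infty(X).
$$
Apply Lemma \ref{lem:null} with $k=2$ and $E=D_{\rm sing}$. The resulting function $\chi$ satisfies $\ell_{dd^c\chi}\geq-n\e$ on $\mathcal N$ and $\ell_{dd^c\chi}\geq1/\e-n\e$ over $E$. Letting $\e\to0$ shows that $m$ has no mass over $E$. Thus $m$ is a measure on $D_{\rm reg}$, annihilated by the adjoint of the Laplacian of $\omega|_D$. By elliptic regularity $m=g\,\omega^{n-1}|_D$, where $g$ is a Gauduchon weight. This contradicts (ii) and proves the claim.

Adding $\chi$ to $f$, with $\e$ small, we may assume that $\alpha=\theta+dd^cf$ satisfies $\ell_\alpha>0$ and is $2$-positive on an open neighbourhood $V$ of $D_{\rm sing}$. At points of $D$ the form $\gamma=dd^c|s_D|^2$ is semi-positive. At $x\in D_{\rm reg}$ it has rank one and kernel $T_xD$, so
$$
\sigma_2(\alpha+A\gamma)=\sigma_2(\alpha)+A\,\sigma_1(\gamma)\,\ell_\alpha(x,T_xD).
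$$
For large $A$ the form $\alpha+A\gamma$ is therefore $2$-positive on the compact set $D\setminus V$. It is also $2$-positive on $D\cap V$. Hence $f+A|s_D|^2$ has the required property.

\smallskip
\emph{Step 3. Gluing.}

Take $\rho$ as in \eqref{eq:barrier}. If $N_\rho=0$ we are done. Otherwise let $D_1,\dots,D_l$ be the components of $N_\rho$, let $D$ be their union, and let $f_i$ be given by Step 2 for $D_i$. We first find a single function $f$, defined near $D$, such that $\theta+dd^cf$ is $2$-positive. If $l=1$ we take $f=f_1$. If $l\geq2$, set
$$
Z=\bigcup_{i\neq j}(D_i\cap D_j),\qquad\psi=\log\sum_i\prod_{j\neq i}|s_{D_j}|^2 .
$$
The function $\psi$ is quasi-plurisubharmonic, smooth off $Z$, and tends to $-\infty$ along $Z$. By Lemma \ref{lem:null} there is a smooth $\chi$ such that $\theta+dd^c\chi$ is $2$-positive on an open set $V\supset Z$.

For small $\e>0$, the form $\theta+dd^c(f_i+\e\psi)$ is $2$-positive on $W_i\setminus Z$, where $W_i$ is a neighbourhood of $D_i$. Choose $M$ such that $f_i+\e\psi>\chi-M+1$ outside $V$ for all $i$. Let $\tilde f_i$ be the regularized maximum of $f_i+\e\psi$ and $\chi-M$. It is smooth, and $\theta+dd^c\tilde f_i$ is $2$-positive on $W_i$. All the $\tilde f_i$ equal $\chi-M$ near $Z$. Since the $D_i$ meet only along $Z$, the $\tilde f_i$ patch to the desired function $f$ on a neighbourhood $W$ of $D$.

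Finally, choose a neighbourhood $W'\Subset W$ of $D$, and $M'$ such that $f-M'<\rho-1$ near $\partial W'$. Let $v$ be the regularized maximum of $\rho$ and $f-M'$ on $W'$, and let $v=\rho$ elsewhere. Since $\rho\to-\infty$ along $D$, the function $v$ is smooth on $X$, and $\theta+dd^cv$ is $2$-positive. This proves Theorem B. \qed

\begin{remark}
Once (i) is known, the proof uses (ii) only for the finitely many components of $N_\rho$. On a manifold without divisors, condition (i) alone is equivalent to the solvability of the $2$-Hessian equation.
\end{remark}

\end{document}
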